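\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[all]{xy}
\usepackage{hyperref}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{setupa}{\bf The Setup for \S 3.1}
\newtheorem*{setupb}{\bf The Setup for \S 3.2}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\alg}{{\rm alg}}
\newcommand{\reg}{{\rm reg}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
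\newcommand{\cW}{{\mathcal W}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\fF}{{\mathfrak F}}

\begin{document}
\title{A Finiteness Theorem for the Homotopy Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the proper smooth families of bounded dimension and degree over a fixed complex variety give only finitely many monodromy actions on the flat connections of given rank on the fibre. The fibres are otherwise arbitrary. The same holds for the action on the whole fundamental group if the rational quotients of the fibres have good minimal models. This is a non-abelian counterpart of Deligne's finiteness theorem for monodromy.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to S$ be a proper smooth morphism with connected fibres between smooth complex varieties. Choose $x\in X$ and put $s=f(x)$. The topological fundamental groups sit in the exact sequence
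\begin{equation}\label{top}
\pi_1(X_s,x)\to\pi_1(X,x)\to\pi_1(S,s)\to1.\tag{$*$}
\end{equation}
Grothendieck established the corresponding sequence of \'etale fundamental groups \cite[Expos\'e X, Corollaire 1.4]{SGA1}. Zhang \cite{Zh} did so for the algebraic fundamental group $\pi^{\alg}$, the Tannakian group of all algebraic flat connections, regular or not. He showed that
\begin{equation}\label{alg}
\pi^{\alg}(X_s,x)\to\pi^{\alg}(X,x)\to\pi^{\alg}(S,s)\to1\tag{$**$}
\end{equation}
is exact.

Exactness leaves open which extensions occur. The basic invariant of the extension is the outer monodromy
$$\mu_f:\pi_1(S,s)\to\Out(\pi_1(X_s,x)).$$
It describes how the connections on $X_s$ are permuted when $s$ moves. Its action on the character varieties of $X_s$ is the monodromy of the non-abelian Gauss--Manin connection \cite[\S 8]{Sim2}; see \cite{LL} for recent work on this action for a single family. In the abelian case, Deligne \cite{De2} proved that over a fixed $S$ only finitely many $\Q$-local systems of given rank occur in the cohomology of smooth projective families. In this paper we prove a finiteness theorem for the non-abelian monodromy.

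For positive integers $n,d$, let $\fF(S,n,d)$ be the class of all $f$ as above whose generic fibre is birational over $\C(S)$ to a hypersurface of degree at most $d$ in $\PP^{n+1}_{\C(S)}$. The coefficients of the hypersurface are arbitrary rational functions. By Matsusaka's big theorem, all smooth polarized families with a given Hilbert polynomial lie in one such class. By \cite{HM}, so do all families of $n$-folds of general type with bounded volume.

For a finitely generated group $N$, let $N_r$ be the quotient of $N$ by the intersection of the kernels of all homomorphisms $N\to\GL_r(\C)$. Thus $\pi_1(X_s,x)_r$ is the part of the fundamental group seen by flat connections of rank $r$. Two outer actions of $\pi_1(S,s)$, on groups $\Lambda$ and $\Lambda'$, are called isomorphic if some isomorphism $\Lambda\cong\Lambda'$ intertwines them. The rational quotient of a variety is the base of its maximal rationally connected fibration.

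\begin{thm}\label{main}
Let $S$ be a smooth complex variety and let $n,d,r$ be positive integers.
\begin{enumerate}
\item As $f$ runs through $\fF(S,n,d)$, the outer actions of $\pi_1(S,s)$ on $\pi_1(X_s,x)_r$ fall into finitely many isomorphism classes.
\item As $f$ runs through the members of $\fF(S,n,d)$ whose fibres have rational quotients with good minimal models, the outer actions of $\pi_1(S,s)$ on $\pi_1(X_s,x)$ fall into finitely many isomorphism classes.
\end{enumerate}
If $S$ is a curve, the number of classes is bounded in terms of $n,d,r$, the genus of $S$ and its number of punctures.
\end{thm}

Part (1) has no hypothesis on the geometry of the fibres. They may be uniruled, non-minimal or non-projective. The hypothesis in (2) holds if the rational quotients have dimension at most $3$ or are of general type \cite{BCHM}, and the good minimal model conjecture predicts that it always holds.

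For families of curves the finiteness goes back to Parshin \cite{Pa} and Arakelov \cite{Ar}, and the uniformity to Caporaso \cite{Cap}. For abelian varieties it is due to Faltings \cite{Fa}. For canonically polarized fibres it follows from the theorem of Kov\'acs and Lieblich \cite{KL} that there are finitely many deformation types of families. Boundedness was extended to polarized fibres with semiample canonical bundle by Ascher and Taji \cite{AT}. For general fibres the families themselves are not bounded, and the analogue of Theorem \ref{main} for $\pi_2$ is already false (Remark \ref{pi2}). Deligne's argument rests on the integrality of traces, and these are not available for outer automorphisms.

In the proof we first work near the generic point of a parameter space $T$ of fibres. We construct a map $\psi:T\to P$ through which the outer monodromy factors up to a finite group. We then show that if a curve $S\dashrightarrow T$ comes from a family which is smooth over all of $S$, its degree in $P$ is bounded, although its degree in $T$ is not. The general case follows by stratifying the parameter space. The degree bound (\S 3.1) uses the method of Viehweg and Zuo \cite{VZ}, applied to multivalued forms of arbitrary degree. The forms are supplied by a theorem of Kawamata, which plays the same role in \cite{PS}.

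Write $M_B(X_s,r)$ for the reduced character variety $\Hom(\pi_1(X_s,x),\GL_r)/\!\!/\GL_r$. It depends only on $\pi_1(X_s,x)_r$, so part (1) gives:

\begin{cor}
For $f\in\fF(S,n,d)$, the varieties $M_B(X_s,r)$ with their $\pi_1(S,s)$-action fall into finitely many isomorphism classes.
\end{cor}

Combining part (2) with Zhang's theorem we obtain:

\begin{cor}\label{sequences}
Let $f$ run through the families in Theorem \ref{main}{\rm(2)}. Assume either that $S$ is a non-complete curve, or that only fibres whose fundamental group has finite centre are allowed. Then there are only finitely many homotopy sequences {\rm(\ref{top})}, and only finitely many homotopy sequences {\rm(\ref{alg})}, up to isomorphisms which are the identity on the group of $S$.
\end{cor}

\section{Preliminaries}

Varieties are irreducible and separated, and they are defined over $\C$ unless we say otherwise. We omit base points. To \emph{shrink} a variety is to replace it by a dense Zariski open subset. A \emph{family} is a proper smooth morphism with connected fibres to a smooth variety.

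Smooth proper varieties which are birational have the same fundamental group and the same finite \'etale coverings; the latter holds over any field \cite[Expos\'e X, Corollaire 3.4]{SGA1}. Suppose that two families over $S$ have birational generic fibres. Over a dense open $S^0\subseteq S$ both are dominated by a third family, through morphisms which are birational on each fibre. Since $\pi_1(S^0)\to\pi_1(S)$ is surjective, the two families have isomorphic outer monodromy.

\subsection{Admissible quotients}
A good minimal model of a variety is a projective birational model with terminal singularities and semiample canonical divisor. Both parts of Theorem \ref{main} will be deduced from the following condition.

\begin{defn}\label{admissible}
Let $F$ be a smooth projective variety. A quotient $\Lambda$ of $\pi_1(F)$ is \emph{admissible} if there are morphisms of smooth projective varieties
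$$F\longleftarrow F'\longleftarrow Y\longrightarrow W$$
such that:
\begin{enumerate}
\item[(a)] $F'\to F$ is finite \'etale and $Y\to F'$ is birational;
\item[(b)] $Y\to W$ and $\pi_1(Y)\to\pi_1(W)$ are surjective, and $\pi_1(Y)\to\Lambda$ factors through $\pi_1(W)$;
\item[(c)] $W$ has a good minimal model. We allow $W$ to be a point.
\end{enumerate}
\end{defn}

A representation $\rho$ of $\pi_1(F)$ has a Shafarevich map $F\dashrightarrow{\rm Sh}_\rho(F)$ \cite{Ko1}. This is a dominant rational map with connected general fibre, and $\rho$ has finite image on the fundamental group of that fibre. We use the structure theorem of Campana, Claudon and Eyssidieux, which builds on work of Zuo.

\begin{thm}[{\cite[Th\'eor\`eme 1]{CCE}}]\label{cce}
Let $F$ be a smooth projective variety and $\rho$ a finite dimensional complex representation of $\pi_1(F)$. After $F$ is replaced by a finite \'etale covering, ${\rm Sh}_\rho(F)$ is birational to the total space of a fibration in abelian varieties over a variety of general type.
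\end{thm}

\begin{prop}\label{examples}
Let $F$ be a smooth projective variety.
\begin{enumerate}
\item The quotient $\pi_1(F)_r$ is admissible for every $r$.
\item If the rational quotient of $F$ has a good minimal model, then $\pi_1(F)$ is admissible.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The variety $\Hom(\pi_1(F),\GL_r)$ is defined over $\Q$. In each of its irreducible components choose a complex point which is generic over $\overline\Q$. An element of $\pi_1(F)$ killed by this point is killed by the whole component. So the direct sum $\rho$ of the chosen representations is faithful on $\pi_1(F)_r$.

By Selberg's lemma and Theorem \ref{cce}, there is a finite \'etale covering $F'$ on which $\rho$ has torsion-free image and for which the conclusion of that theorem holds. Let $Y\to W$ be a smooth projective model of the Shafarevich map of $F'$, smooth over a dense open $W^0\subseteq W$. It has connected fibres, so it is surjective on $\pi_1$.

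On a fibre over $W^0$ the image of $\rho$ is finite, hence trivial. Thus $\rho$ induces a representation of $\pi_1(W^0)$. Each prime divisor in $W\setminus W^0$ is dominated by a prime divisor of $Y$, so some power of its meridian is killed by $\rho$. As the image is torsion-free, the meridian itself is killed. This proves (b).

The Kodaira dimension is additive for fibrations over a base of general type \cite{Vi1}. Hence the fibration in abelian varieties is the Iitaka fibration of $W$. A smooth projective variety has a good minimal model if the general fibre of its Iitaka fibration has one \cite[Theorem 4.4]{Lai}. This proves (c).

(2) Take $F'=F$ and let $Y\to W$ be a model of the maximal rationally connected fibration. It induces an isomorphism on $\pi_1$ \cite[Theorem 5.2]{Ko1}.
\end{proof}

\subsection{Two positivity theorems}
Let $h:\cW\to B$ be a flat morphism of projective varieties with connected fibres. It is \emph{weakly semistable} \cite{AK} if $B$ is smooth, all fibres are reduced, and $h$ is toroidal for boundaries $\partial B$ and $\partial\cW=h^{-1}(\partial B)$. In this case $\cW$ is normal and $h$ is smooth over $B\setminus\partial B$. The sheaf $\Omega^1_{\cW/B}(\log)$ is locally free with determinant $\omega_{\cW/B}$. In the analytic topology it is locally generated by forms $d\varphi/\varphi$, where $\varphi$ is holomorphic and invertible outside $\partial\cW$.

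\begin{thm}[Abramovich--Karu, Kawamata, Viehweg]\label{kawamata}
Let $K$ be an algebraically closed field of finite transcendence degree over $\C$, and let $V$ be a smooth projective variety over $K$ with a good minimal model. Then there are
\begin{enumerate}
\item a weakly semistable morphism $h:\cW\to B$ and a $\C$-embedding $\C(B)\subseteq K$, such that $V$ is birational to $\cW\times_B\Spec K$;
\item an ample line bundle $H$ on $B$, an integer $m>0$ and a non-zero section
$$\sigma\in H^0(\cW,\omega_{\cW/B}^{m}\otimes h^*H^{-1}).$$
\end{enumerate}
\end{thm}

We recall how this statement is assembled. Choose a minimal algebraically closed subfield of $K$, containing $\C$, over which $V$ is birationally defined. A model over this field is a fibre space of maximal variation. By \cite[Theorem 0.3]{AK} it can be taken weakly semistable. For such a fibre space whose geometric generic fibre has a good minimal model, some $h_*\omega^k_{\cW/B}$ is big, by \cite[Theorem 1.1]{Ka} and \cite[Theorem 3.5]{Vi2}. So for some $a$ the reflexive hull of $\Sym^a(h_*\omega^k_{\cW/B})\otimes H^{-1}$ is generically generated by global sections. Multiplication gives a non-zero $\sigma$, with $m=ak$, outside the preimage of a subset of codimension at least $2$ in $B$. It extends because $h$ is flat and $\cW$ is normal.

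\begin{thm}[\cite{St}, \cite{Sim1}, \cite{Zuo}]\label{hodge}
Let $z:Z\to C$ be a semistable morphism from a smooth projective variety to a smooth projective curve, smooth outside a finite set $\Sigma\subset C$. Fix $w\ge0$. Then the sheaves
$$\cE^q=R^qz_*\Omega^{w-q}_{Z/C}(\log z^{-1}\Sigma)$$
are locally free. Every invertible subsheaf of $\cE^q$ which is killed by the Kodaira--Spencer map $\theta:\cE^q\to\cE^{q+1}\otimes\Omega^1_C(\log\Sigma)$ has degree at most $0$.
\end{thm}

\section{The finiteness of the homotopy sequence}

\subsection{The degree bound}

\begin{setupa}
Let $S$ be a smooth curve of genus $g$ with $\ell$ punctures. Let $\bar S$ be its completion and $D=\bar S\setminus S$. Put
$$\cK=\Omega^1_{\bar S}(\log D),\qquad e(S)=\max(0,2g-2+\ell).$$
Let $f:X\to S$ be a family. Extend it to $\bar f:\bar X\to\bar S$, where $\bar X$ is smooth and proper and $\Delta=\bar f^{-1}(D)_{\rm red}$ has simple normal crossings. Since $f$ is smooth, the sheaf
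$$\Omega=\Omega^1_{\bar X}(\log\Delta)/\bar f^*\cK$$
is locally free. We write $\Omega^p$ for its exterior powers.
\end{setupa}

In the next statement the covering $\pi$ may ramify anywhere, and its ramification does not enter the bound.

\begin{prop}\label{arakelov}
Consider a commutative square of surjective morphisms
$$\xymatrix{Z\ar[r]^{\pi}\ar[d]_{z}&\bar X\ar[d]^{\bar f}\\ C\ar[r]^{\nu}&\bar S,}$$
where $C$ is a smooth projective curve, $Z$ is a smooth projective variety and $\pi$ is generically finite. Let $A$ be a line bundle on $C$ which admits a non-zero map $z^*A\to\pi^*\Omega^w$. Then
$$\deg A\le w\,e(S)\deg\nu.$$
\end{prop}

\begin{proof}
The ratio $\deg A/\deg\nu$ does not change if $C$ is replaced by a finite covering. By Stein factorization and semistable reduction we may therefore assume that $z$ is semistable. Choose a finite set $\Sigma\supseteq\nu^{-1}(D)$ outside which $z$ is smooth. Pull back of forms maps the exact sequence
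$$0\to z^*\nu^*\cK\otimes\pi^*\Omega^{p-1}\to\pi^*\Omega^p_{\bar X}(\log\Delta)\to\pi^*\Omega^p\to0$$
to the exact sequence
$$0\to z^*\Omega^1_C(\log\Sigma)\otimes\Omega^{p-1}_{Z/C}(\log)\to\Omega^p_Z(\log z^{-1}\Sigma)\to\Omega^p_{Z/C}(\log)\to0.$$
The connecting maps of the second sequence are the maps $\theta$ of Theorem \ref{hodge}. Let $\cI^q\subseteq\cE^q$ be the image of $R^qz_*\pi^*\Omega^{w-q}$. Comparing the connecting maps of the two sequences, we get
$$\theta(\cI^q)\subseteq\cI^{q+1}\otimes\nu^*\cK\subseteq\cE^{q+1}\otimes\Omega^1_C(\log\Sigma).$$

Since $\pi$ is generically \'etale, the given map induces a non-zero map $A\to\cI^0$. Iterating $\theta$ gives maps
$$A\otimes\nu^*\cK^{-q}\to\cI^q.$$
Take the largest $q$ for which this map is non-zero; then $q\le w$. The map is injective because $\cE^q$ is locally free, and its image is killed by $\theta$. Theorem \ref{hodge} now gives
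$$\deg A\le q\deg\nu^*\cK\le w\,e(S)\deg\nu.\qedhere$$
\end{proof}

\begin{prop}\label{degree}
Let $h:\cW\to B$, $H$, $m$, $\sigma$ be as in Theorem \ref{kawamata}, and let $w$ be the relative dimension of $h$. Let $B^0\subseteq B\setminus\partial B$ be a dense open set over which $\sigma$ does not vanish identically on any fibre. Let $\nu:C\to\bar S$ be a finite morphism of smooth projective curves, and let $b:C\to B$ be a morphism whose image meets $B^0$.

Suppose that some connected finite \'etale covering of $X\times_S\Spec\C(C)$ has a dominant rational map over $\C(C)$ to $\cW\times_B\Spec\C(C)$. Then
$$\deg b^*H\le m\,w\,e(S)\deg\nu.$$
\end{prop}

\begin{proof}
Let $\lambda:X'\to\bar X$ be the normalization of $\bar X$ in the function field of the covering. It is finite, and it is \'etale over the generic fibre of $\bar f$. We have a morphism $f':X'\to C$ and a rational map $v:X'\dashrightarrow\cW$ with $hv=bf'$.

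The generic stalk of $\lambda^*\Omega$ is $\Omega^1_{\C(X')/\C(C)}$. So pull back of forms defines a rational homomorphism
$$dv:v^*\Omega^1_{\cW/B}(\log)\dashrightarrow\lambda^*\Omega.$$
It is generically injective, by the dominance assumption. We claim that it is regular at the general point of every prime divisor $G\subset X'$. The map $v$ is defined there, since $X'$ is normal and $\cW$ is proper.

Suppose that $G$ dominates $C$. At its general point $\lambda$ is \'etale and $\lambda^*\Omega=\Omega^1_{X'/C}$, and $v$ maps this point outside $\partial\cW$. So the claim is clear.

Suppose that $G$ lies in a fibre. Near a general point of $\lambda(G)$ choose analytic coordinates $x_0,\dots,x_n$ in which a local parameter of $\bar S$ equals $x_0^a$. Then $\Omega$ is free on $dx_1,\dots,dx_n$, whether or not the fibre lies over $D$. Near a general point of $G$ there are coordinates $y_0,x_1,\dots,x_n$ with $x_0=y_0^k$. The class of $dy_0$ in $\lambda^*\Omega$ is zero. Let $\varphi$ be a local holomorphic function on $\cW$ which is invertible outside $\partial\cW$. Near our point, $v^{-1}(\partial\cW)$ is contained in $G$. So $v^*\varphi=y_0^j\varepsilon$ for a unit $\varepsilon$, and
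$$dv\Big(\frac{d\varphi}{\varphi}\Big)=\sum_{i=1}^n\frac1\varepsilon\frac{\partial\varepsilon}{\partial x_i}\,dx_i$$
is regular. Such forms generate $\Omega^1_{\cW/B}(\log)$, and the claim follows.

Hence $\sigma$ pulls back to a non-zero section $\xi$ of the vector bundle
$$(\lambda^*\Omega^w)^{\otimes m}\otimes f'^*b^*H^{-1}$$
which is regular in codimension $1$. Since $X'$ is normal, $\xi$ is regular everywhere. At the generic point it lies in the $m$-th tensor power of a line, namely the image of $v^*\omega_{\cW/B}$ in $\lambda^*\Omega^w$.

Choose a finite covering $C'\to C$ on which $b^*H$ becomes the $m$-th power of a line bundle $A$. After a further finite extension of the function field we can extract an $m$-th root of $\xi$. More precisely, there is a smooth projective variety $Z$ with a generically finite surjective morphism to $X'$ and a compatible morphism $z:Z\to C'$, such that $\xi$ pulls back to $\eta^{\otimes m}$ for a rational section $\eta$ of $\pi^*\Omega^w\otimes z^*A^{-1}$. Here $\pi$ is the composite $Z\to\bar X$. As $\eta^{\otimes m}$ is regular, so is $\eta$. Proposition \ref{arakelov} gives
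$$\deg(C'/C)\deg b^*H=m\deg A\le m\,w\,e(S)\deg(C'/C)\deg\nu.\qedhere$$
\end{proof}

\subsection{The monodromy near a generic point}

\begin{setupb}
Let $p:\cX\to T$ be a projective family and let $N$ be the fundamental group of a fibre. Let $\Lambda$ be the quotient of $N$ by a characteristic subgroup. It determines a quotient of the fundamental group of every fibre, and we assume that all these quotients are admissible. Let
$$\mu:\pi_1(T)\to\Out(\Lambda)$$
be the outer monodromy and $\Gamma$ its image. Shrinking $T$ does not change $\Gamma$.

A family $f:X\to S$ over a curve is \emph{induced by} a rational map $\phi:S\dashrightarrow T$ if its generic fibre is birational over $\C(S)$ to $\cX\times_T\Spec\C(S)$. In this case $\mu\circ\phi_*$ factors through $\pi_1(S)$. The resulting homomorphism $\pi_1(S)\to\Gamma$, well defined up to conjugation, is the outer monodromy of $f$ on $\Lambda$.
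\end{setupb}

Note that $\phi$ may fail to be defined at arbitrarily many points of $S$.

\begin{prop}\label{period}
After shrinking $T$, there are a projective variety $P$ with an ample line bundle $L$, a dense open $P^0\subseteq P$, a morphism $\psi:T\to P^0$, a finite normal subgroup $\Phi\subseteq\Gamma$ and a constant $c_0$ with the following properties.
\begin{enumerate}
\item The homomorphism $\pi_1(T)\to\Gamma/\Phi$ factors through a homomorphism
$$\bar\mu:\pi_1(P^0)\to\Gamma/\Phi.$$
\item Suppose that a family over a smooth curve $S$ is induced by $\phi$, and let $u:\bar S\to P$ be the morphism extending $\psi\phi$. Then
$$\deg u^*L\le c_0\,e(S).$$
\end{enumerate}
\end{prop}

\begin{proof}
We use the covering $T_1\to T$ and the morphism $\beta:T_1\to B^0$ of Lemma \ref{spread} below. Let $G$ be the Galois group of the covering and $\delta$ its order. The morphism $t\mapsto\sum_{\gamma\in G}[\beta(\gamma t)]$ descends to
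$$\psi_0:T\to\Sym^\delta B.$$
Let $P_1$ be the closure of its image, and let $P$ be the normalization of $P_1$ in the algebraic closure of $\C(P_1)$ in $\C(T)$. The line bundle $H^{\boxtimes\delta}$ descends to an ample line bundle on $\Sym^\delta B$. Its pull back $L$ to $P$ is ample.

The rational map $\psi:T\dashrightarrow P$ has geometrically irreducible generic fibre. By generic smoothness and generic topological triviality \cite[Corollaire 5.1]{Ve}, we may shrink $T$ so that $\psi$ is a morphism and a locally trivial fibration, with smooth connected fibres, over a dense open $P^0\subseteq P$. If $U$ is a fibre, the sequence
$$\pi_1(U)\to\pi_1(T)\to\pi_1(P^0)\to1$$
is exact. So $\Phi=\mu(\pi_1(U))$ is normal in $\Gamma$.

On a connected component $U_1$ of the preimage of $U$ in $T_1$, the map $\beta$ takes finitely many values and is therefore constant. By Lemma \ref{finite} below, $\mu(\pi_1(U_1))$ is finite. It has finite index in $\Phi$, so $\Phi$ is finite. This proves (1).

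For (2), choose a finite covering $\nu:C\to\bar S$ such that $\phi\nu$ lifts to $\phi_1:C\dashrightarrow T_1$. For $\gamma\in G$ let $b_\gamma:C\to B$ be the morphism extending $\beta\gamma\phi_1$. By construction,
$$\nu^*u^*L\cong\bigotimes_{\gamma\in G}b_\gamma^*H.$$
Pull back the diagram of Lemma \ref{spread} along $\gamma\phi_1$. We obtain a connected finite \'etale covering of $\cX\times_T\Spec\C(C)$ with a dominant rational map to the generic fibre of $b_\gamma^*\cW$. Finite \'etale coverings are birational invariants, so $b_\gamma$ satisfies the hypothesis of Proposition \ref{degree}. Summing over $\gamma$ and dividing by $\deg\nu$, we get (2) with $c_0=\delta mw$.
\end{proof}

\begin{lem}\label{spread}
After shrinking $T$, there are a connected finite \'etale Galois covering $T_1\to T$, data $h:\cW\to B$, $H$, $m$, $\sigma$, $B^0$ as in Proposition \ref{degree}, a morphism $\beta:T_1\to B^0$, and morphisms of projective families over $T_1$
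$$\cX\times_TT_1\longleftarrow\cX'\longleftarrow\cY\longrightarrow\cW\times_BT_1$$
whose fibre at every point of $T_1$ satisfies conditions {\rm(a)} and {\rm(b)} of Definition \ref{admissible}.
\end{lem}

\begin{proof}
We may assume that $T$ is affine. The family $p$ is defined over a countable algebraically closed subfield $k\subset\C$, with base $T_k$. Choose $t\in T(\C)$ lying over the generic point of $T_k$. It embeds $k[T_k]$ into $\C$.

Choose a diagram as in Definition \ref{admissible} for the fibre $\cX_t$. It is defined over a finitely generated $k$-algebra $R\subset\C$ containing $k[T_k]$. Put $T_2=\Spec(R\otimes_k\C)$. This is an irreducible variety, and the inclusion $R\subset\C$ defines a point $t_2\in T_2$ above $t$. After localizing $R$, the map $T_2\to T$ is smooth, and we have morphisms of projective families
$$\cX\times_TT_2\longleftarrow\cX'\longleftarrow\cY\longrightarrow\cV$$
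over $T_2$ whose fibre at $t_2$ is the chosen diagram. We may assume that the first is finite \'etale, the second is birational on each fibre, and the third is surjective.

Over a contractible open subset of $T_2(\C)$, each of these families is homotopy equivalent to any of its fibres, by the inclusion. Hence the diagram of fundamental groups of the fibres is locally constant. Since $T_2(\C)$ is connected and the kernel of $N\to\Lambda$ is characteristic, condition (b) holds at every point of $T_2$.

Choose a locally closed subvariety $T_3\subseteq T_2$ through $t_2$ which is \'etale over $T$. Its generic point lies over the generic point of $\Spec R$, because $t_2$ does. The existence of a good minimal model is insensitive to extensions of algebraically closed fields. So the geometric generic fibre $V$ of $\cV$ over $T_3$ has a good minimal model.

Apply Theorem \ref{kawamata} to $V$, with $K=\overline{\C(T)}$. Choose a finite Galois extension of $\C(T)$ in $K$ which contains $\C(T_3)$ and $\C(B)$, and over which the birational map between $V$ and $\cW\times_B\Spec K$ is defined. Let $T_1$ be the normalization of $T$ in this extension. Pull back the diagram to a dense open subset of $T_1$, and replace $\cY$ by a resolution of the resulting rational map to $\cW$. The map $\beta:T_1\dashrightarrow B$ is dominant. After shrinking $T$ all the required properties hold, since birational modifications do not affect conditions (a) and (b).
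\end{proof}

\begin{lem}\label{finite}
Let $U_1\subseteq T_1$ be a smooth locally closed subvariety on which $\beta$ is constant. Then $\mu(\pi_1(U_1))$ is finite.
\end{lem}

\begin{proof}
Let $W$ be the fibre of $h$ over the point $\beta(U_1)$, and let $Y$ be a fibre of $\cY$ over $U_1$. The image $\Lambda'$ of $\pi_1(Y)$ in $\Lambda$ has finite index.

The projection $\cY|_{U_1}\to W$ gives a homomorphism $\pi_1(\cY|_{U_1})\to\pi_1(W)$ which is already surjective on $\pi_1(Y)$. Hence every $\gamma\in\pi_1(U_1)$ has a lift $\tilde\gamma\in\pi_1(\cY|_{U_1})$ with trivial image in $\pi_1(W)$. Transport along $\tilde\gamma$, and along its image in $\cX$, gives compatible automorphisms of $\pi_1(Y)$ and of $N$. The first one induces the identity of $\pi_1(W)$. By condition (b), $\mu(\gamma)$ is therefore represented by an automorphism of $\Lambda$ which fixes $\Lambda'$ pointwise.

Let $\Lambda''\subseteq\Lambda'$ be a normal subgroup of finite index in $\Lambda$, with centre $Z(\Lambda'')$. Let $A$ be the group of automorphisms of $\Lambda$ fixing $\Lambda''$ pointwise. Those which also act trivially on $\Lambda/\Lambda''$ form a subgroup $A_0$ of finite index. Sending $\alpha$ to the function $y\mapsto\alpha(y)y^{-1}$ identifies $A_0$ with the group of cocycles $Z^1(\Lambda/\Lambda'',Z(\Lambda''))$, and coboundaries correspond to inner automorphisms. Thus the image of $A_0$ in $\Out(\Lambda)$ is a quotient of $H^1(\Lambda/\Lambda'',Z(\Lambda''))$, which is an abelian torsion group.

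So the finitely generated group $\mu(\pi_1(U_1))$ has an abelian torsion subgroup of finite index. It is therefore finite.
\end{proof}

\begin{thm}\label{generic}
Shrink $T$ as in Proposition \ref{period}. For all $g,\ell$ there is a number $c$ such that, for every smooth curve $S$ of genus $g$ with $\ell$ punctures, the families over $S$ induced by rational maps to $T$ give at most $c$ conjugacy classes of homomorphisms $\pi_1(S)\to\Gamma$.
\end{thm}

\begin{proof}
Let $f$ be induced by $\phi$, and let $u:\bar S\to P$ be as in Proposition \ref{period}. Put $S_u=S\cap u^{-1}(P^0)$. Let $\bar\mu_f:\pi_1(S)\to\Gamma/\Phi$ be the monodromy of $f$ modulo $\Phi$. By Proposition \ref{period}(1), the diagram
$$\xymatrix{\pi_1(S_u)\ar[r]^{u_*}\ar@{>>}[d]&\pi_1(P^0)\ar[d]^{\bar\mu}\\ \pi_1(S)\ar[r]^{\bar\mu_f}&\Gamma/\Phi}$$
commutes. By Proposition \ref{period}(2), we can apply Lemma \ref{isotopy} below with $\epsilon=c_0e(S)$. If two families give maps $u,u'$ in the same class, the diagram shows that their monodromies modulo $\Phi$ are conjugate. Indeed, the homeomorphism in the lemma induces an inner automorphism of $\pi_1(S)$. So $\bar\mu_f$ lies in one of at most $c_1$ conjugacy classes.

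The group $\pi_1(S)$ is generated by $2g+\ell$ elements. Hence a homomorphism to $\Gamma/\Phi$ has at most $|\Phi|^{2g+\ell}$ lifts to $\Gamma$. We can take $c=c_1|\Phi|^{2g+\ell}$.
\end{proof}

\begin{lem}\label{isotopy}
Given $P,L,P^0$ and numbers $g,\ell,\epsilon$, there is a number $c_1$ with the following property. Let $S$ be a smooth curve of genus $g$ with $\ell$ punctures. The morphisms $u:\bar S\to P$ with $\deg u^*L\le\epsilon$ whose image meets $P^0$ can be divided into at most $c_1$ classes such that, for $u,u'$ in one class, there is a homeomorphism $\tau$ of $S$ which is isotopic to the identity, maps $S_u$ onto $S_{u'}$, and makes $u'\tau$ homotopic to $u$ as a map $S_u\to P^0$.
\end{lem}

\begin{proof}
Choose a smooth projective curve $\mathcal S\to M$ with $\ell$ disjoint sections, over a scheme $M$ of finite type, in which every curve of genus $g$ with $\ell$ marked points occurs. The pairs consisting of a point of $M$ and a morphism $u$ as in the statement are the points of a scheme $\mathcal H$ of finite type over $M$, since the graphs have only finitely many Hilbert polynomials.

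Let $\mathcal Z\subset\mathcal S\times_M\mathcal H$ be the closed set of pairs $(y,u)$ such that $y$ is a marked point or $u(y)\notin P^0$. It is finite over $\mathcal H$. Divide $\mathcal H$ into finitely many locally closed strata over each of which $\mathcal Z$, with its reduced structure, is finite \'etale.

For a point of $M$ representing $S$, take as classes the connected components of the fibres of the strata over this point. Their number is bounded independently of the point. Along a path $u_t$ in one class, the finite sets $\bar S\setminus S_{u_t}$ move by an isotopy which fixes the marked points. Extend it to an isotopy $\tau_t$ of $\bar S$ starting from the identity. Then $u_t\tau_t:S_{u_0}\to P^0$ is the required homotopy.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $S$ is a curve. Let $\mathcal P$ be the scheme of finite type which parametrizes the integral hypersurfaces of degree at most $d$ in $\PP^{n+1}$. Every $f\in\fF(S,n,d)$ gives a rational map $\phi:S\dashrightarrow\mathcal P$.

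Let $T$ be any locally closed subvariety of $\mathcal P$. By resolution of singularities and generic smoothness, after shrinking $T$ there is a projective family $\cX\to T$ whose fibres map birationally onto the corresponding hypersurfaces. Let $N$ be the fundamental group of a fibre.

For part (1) take $\Lambda=N_r$. By Proposition \ref{examples}(1) we are in the Setup for \S 3.2.

For part (2) take $\Lambda=N$. Spread out the maximal rationally connected fibration of the generic fibre \cite[IV.5]{Ko2}. After shrinking $T$ we obtain a projective family $\cR\to T$ and dominant rational maps $\cX_t\dashrightarrow\cR_t$ with rationally connected general fibres. The geometric generic fibre of $\cR$ is not uniruled \cite{GHS}, so no fibre is \cite[IV.1]{Ko2}. Thus $\cR_t$ is the rational quotient of $\cX_t$ for every $t$. In a smooth projective family, if one fibre has a good minimal model then all fibres do \cite[Theorem 1.2]{HMX}. So either we are in the Setup for \S 3.2, by Proposition \ref{examples}(2), or none of the families under consideration is induced by a map to $T$.

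In both parts we may thus shrink $T$, independently of $S$, so that either Theorem \ref{generic} applies or $T$ induces none of our families. By noetherian induction, $\mathcal P$ is a finite disjoint union of such varieties $T$. For each $f$, the map $\phi$ sends the generic point of $S$ into one of them, and $f$ is induced by $\phi$. Conjugate homomorphisms to $\Gamma\subseteq\Out(\Lambda)$ are isomorphic outer actions. Adding up the bounds of Theorem \ref{generic} proves the theorem for curves, including the uniformity.

Now let $\dim S>1$. Embed a dense affine open subset of $S$ in an affine space. The general linear sections of dimension $1$ are smooth curves $C$ of fixed genus and number of punctures, and $\pi_1(C)\to\pi_1(S)$ is surjective \cite[Part II, 5.1]{GM}. Take finitely many families in $\fF(S,n,d)$ with pairwise non-isomorphic outer actions. For general $C$ their restrictions lie in $\fF(C,n,d)$. By surjectivity, the restrictions still have pairwise non-isomorphic outer actions. So the number of families is at most the bound for curves of this type.

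Finally, if $S$ is a point, we apply the result to constant families over a curve.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sequences}]
By Theorem \ref{main}(2) we may fix $N=\pi_1(X_s)$ and the outer action $\mu_f$. If $S$ is a non-complete curve, then $\pi_2(S)=0$ and $\pi_1(S)$ is free. The sequence (\ref{top}) is then short exact, and it is determined by $\mu_f$.

Suppose that the centre $Z(N)$ is finite. The group $\pi_1(X)$ acts on $N$, and it surjects onto
$$E=\Aut(N)\times_{\Out(N)}\pi_1(S).$$
The kernel is the image of $Z(N)$. So $E$ is finitely presented, and it has only finitely many extensions by abelian groups of order at most $|Z(N)|$. For each extension, $N\to E$ has only finitely many lifts. This proves the assertion for (\ref{top}).

It remains to show that (\ref{top}) determines (\ref{alg}). Let $\pi^{\reg}$ be the quotient of $\pi^{\alg}$ which corresponds to regular connections. By \cite{De1} it is the pro-algebraic completion of $\pi_1$, and $\pi^{\alg}(X_s)=\pi^{\reg}(X_s)$. The completion of (\ref{top}) is exact, because the Zariski closure of a normal subgroup is normal. We claim that
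$$\pi^{\alg}(X)\to\pi^{\reg}(X)\times_{\pi^{\reg}(S)}\pi^{\alg}(S)$$
is an isomorphism. By the exactness of (\ref{alg}), both sides are extensions of $\pi^{\alg}(S)$. The kernels are the images of $\pi^{\alg}(X_s)$ in $\pi^{\alg}(X)$ and in $\pi^{\reg}(X)$ respectively. As $X_s$ is proper, every connection on $X$ has the same restriction to $X_s$ as the regular connection with the same monodromy. So the two images are the same quotient of $\pi^{\alg}(X_s)$. This proves the claim and the corollary.
\end{proof}

\begin{rmk}\label{pi2}
{\bf(I).} Theorem \ref{main} does not extend to $\pi_2$, even for polarized families with a fixed Hilbert polynomial. Let $S$ be an elliptic curve, $A=S\times S$ and $0\ne a\in S$. For $m\ge1$ let $X_m\to S$ be the blow-up of $A\times S$ along the disjoint sections $s\mapsto(0,0)$ and $s\mapsto(ms,a)$. The second homotopy group of a fibre is the free $\Z[\pi_1(A)]$-module on the two exceptional curves. A loop of $X_m$ lying over $\gamma\in\pi_1(S)$ acts on it by a diagonal matrix, and the ratio of the two entries is $(m\gamma,0)\in\pi_1(A)$ or its inverse. So the action determines $m$.

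{\bf(II).} Deligne's theorem needs only a bound on the rank of the local system. We do not know whether the bounds $n$ and $d$ in Theorem \ref{main} can be replaced by fixing the group $\pi_1(X_s)$.
\end{rmk}

\end{document}
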